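\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
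\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\tGr}{\widetilde{\mathrm{Gr}}}
\newcommand{\Mgp}{\bar M^{\mathrm{gp}}}
\newcommand{\secdesc}[1]{\begin{quote}\footnotesize #1\end{quote}}

\title{Olsson edges and logarithmically smooth models of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An Olsson edge interpolates between the two ends of a degenerating isomorphism. We show that, under a transversality condition, the geometric invariant theory quotients met along such an edge have a logarithmically smooth common refinement, in any characteristic. Applied to loop rotation, this gives smooth models of the stacks of $G$-shtukas for every split reductive group $G$, any number of legs, arbitrary coweights and any reduced level. The models are logarithmically smooth over the whole power of the curve, including where the legs meet the level. We also extend Lafforgue's compactification of the Lang isogeny from general linear groups to all reductive groups.
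\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Shtukas with level structure}
A level structure on a shtuka ceases to be defined when a leg runs into the level. We construct smooth models across this locus, using the relative toric geometry studied by Battistella, Carocci and Wise~\cite{BCW}.

Let $C$ be a smooth, projective, geometrically connected curve over $\Fq$, let $N\subset C$ be a reduced divisor, and let $G$ be a split connected reductive group. Write $F$ for the $q$-Frobenius. A \emph{shtuka} with legs $x_1,\dots,x_n$ is a sequence of $G$-bundles $\cE_0,\dots,\cE_n$ on $C$, with $\cE_i$ a modification of $\cE_{i-1}$ at $x_i$, together with an isomorphism $\cE_0\simeq F^*\cE_n$. Bounding the modifications by dominant coweights $\mu_1,\dots,\mu_n$ gives a Deligne--Mumford stack $\Sht$ over $C^n$~\cite{Var}.

Choose equivariant resolutions $\tGr_i$ of the Schubert varieties $\Gr^{\le\mu_i}$, as in Section~\ref{sec:levels}. If $\mu_i$ is minuscule, the Schubert variety itself will do. Let $\Sht_N^\circ$ be the stack of shtukas with legs outside $N$, with modifications lifted to the $\tGr_i$, and with a trivialization along $N$ compatible with Frobenius.

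\begin{theorem}\label{thm:main}
There is a smooth Deligne--Mumford stack $\Sht_N$, representable and proper over $\Sht$, with the following properties.
\begin{enumerate}
\item Its restriction to $(C\smallsetminus N)^n$ is $\Sht_N^\circ$, and the complement is a simple normal crossings divisor.
\item It is logarithmically smooth over $(C,N)^n$.
\item The action of $G(\cO_N)$ on $\Sht_N^\circ$ extends to $\Sht_N$.
\end{enumerate}
\end{theorem}

No condition is imposed on the characteristic. The same construction treats the pro-$p$ Iwahori level, and the parahoric levels defined by parabolic subgroups of $G$. See Theorem~\ref{thm:shtukas} for the general statement and the proof.

\subsection{The Lang isogeny}
Level structures also degenerate at infinity, where the Frobenius isomorphism of a shtuka tends to the boundary of a compactification of the group. The local problem there is to compactify the Lang isogeny.

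\begin{theorem}\label{thm:lang}
Let $G$ be any connected reductive group over $\Fq$, and let $\bar G$ be a smooth projective toroidal compactification of $G$ with simple normal crossings boundary. There is a smooth projective compactification $Y$ of $G$, with simple normal crossings boundary, such that
\begin{enumerate}
\item left translation by $G$ and right translation by $G(\Fq)$ extend to $Y$;
\item the identity and the Lang isogeny $x\mapsto F(x)x^{-1}$ extend to morphisms $Y\to\bar G$.
\end{enumerate}
\end{theorem}

See Section~\ref{sec:lang} for the proof, and Corollary~\ref{cor:level} for the consequence for level structures.

\subsection{Transport along an edge}
Both theorems come from one construction, Theorem~\ref{thm:transport}. The Olsson edge of length $t$ is the stack $[\{ab=t\}/\Gm]$. A projective family over it has two ends, which are identified where $t\ne0$. They are connected by a sequence of geometric invariant theory quotients, and we take the normalized closure of the common open set in the product of these quotients. Its points are broken $\Gm$-orbits.

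This space is logarithmically smooth when the ambient tangent bundle is spanned by two kinds of vector fields: those which can be pushed forward along an orbit, and those which can be pushed backward. For the Lang isogeny they come from two opposite Borel subalgebras. For shtukas, the edge parameterizes the size of a bubble that separates a leg from the level. The torus then acts by loop rotation, and the vector fields come from the two halves of the loop algebra.

\subsection{History}
Drinfeld's level structures give regular models of his modular varieties at every level~\cite{Dri74}, but they rely on one-dimensional formal groups. Integral models of shtukas for general groups and deeper levels were constructed by Bieker~\cite{Bie}. At parahoric level, the singularities are those of the local models of Shimura varieties. Equivariant resolutions were found in particular cases by Genestier, Faltings and G\"ortz~\cite{Gen,Fal,Gor}, and recently by Yang, Zachos and Zhao~\cite{YZZ}. Pappas discusses the general problem in~\cite{Pap}. We know of no earlier published construction that covers arbitrary groups, coweights and numbers of legs.

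For general linear groups, Theorem~\ref{thm:lang} is due to Lafforgue. He deduced it from his compactification of $\mathrm{PGL}_r^3/\mathrm{PGL}_r$, and used it to resolve compactified stacks of Drinfeld shtukas with reduced level~\cite{Laf99,Laf02}; see also~\cite{Lau}. We follow him in intersecting a compactified correspondence with the graph of Frobenius. His correspondence is built from thin Schubert cells, and so is particular to type~A. Ngo Dac and Varshavsky have recently compactified stacks of $\mathrm{GL}_r$-shtukas with arbitrary modifications~\cite{NV}. That problem is complementary to the one in Theorem~\ref{thm:main}.

Several other ideas are borrowed. Thaddeus described complete collineations by broken orbits and by inverse limits of quotients~\cite{Tha}. Martens and Thaddeus compactified reductive groups by equivariant bundles on chains of lines~\cite{MT}, and Solis used loop groups in a related way~\cite{Sol}. Over $\mathbf C$, spaces of broken orbits in convex varieties are studied in~\cite{ORSW}. The space of hyperbolas in Section~\ref{sec:hyperbolas} is Drinfeld's~\cite{Dri13}, and our transversality argument is a logarithmic relative of Kleiman's~\cite{Kle}. Olsson cones and the bundles on them are taken from~\cite{BCW}, where the link with Lafforgue's compactifications is suggested.

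\section{Logarithmic preliminaries}
\secdesc{fixes terminology; gives two smoothness criteria and two ways of removing mild singularities}

\subsection{Conventions}
We work with algebraic stacks locally of finite type over a perfect field $k$, and write $\cA=[\A^1/\Gm]$. Logarithmic structures are fine and saturated. So are fibre products of logarithmic stacks, which are therefore finite over the ordinary fibre products. We write $X^\circ$ for the locus where the logarithmic structure of $X$ is trivial, and $\cT_X$ for the \emph{logarithmic} tangent bundle.

If $X$ is logarithmically smooth over $k$, then it is normal, $X^\circ$ is dense, and the logarithmic structure is the divisorial one defined by $X\smallsetminus X^\circ$~\cite{Kat94}. A morphism of such stacks is thus logarithmic as soon as it sends $X^\circ$ into $Y^\circ$. A morphism of such schemes is logarithmically smooth if it is surjective on logarithmic tangent bundles~\cite[3.12]{Kat89}.

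A \emph{pair} is a smooth stack with a finite labelled family of smooth divisors that cross normally. These \emph{boundary divisors} may be empty or disconnected. A pair is given its divisorial logarithmic structure.

Suppose that a connected linear group $H$ acts on a projective pair $\Lambda$ and preserves the boundary divisors. We call $\Lambda$ \emph{logarithmically homogeneous} if $\operatorname{Lie}H$ generates $\cT_\Lambda$. We shall use two results of Sumihiro~\cite{Sum}: such a $\Lambda$ has an $H$-linearized very ample line bundle, and a normal variety with an action of a split torus is covered by invariant affine open subsets.

\subsection{Smoothness criteria}

\begin{lemma}\label{lem:transverse}
Let $X_1\to X\leftarrow X_2$ be morphisms of logarithmically smooth schemes. Suppose that the difference map $\cT_{X_1}\oplus\cT_{X_2}\to\cT_X$ is surjective at every point of $X_1\times_XX_2$. Then this fibre product is logarithmically smooth, and its logarithmic tangent bundle is the kernel of that map.
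\end{lemma}
\begin{proof}
Let $R_0\subset R$ be a strict square-zero extension of affine logarithmic schemes, with ideal $J$. Lift an $R_0$-point of the fibre product to $X_1$ and to $X_2$ separately. The resulting maps to $X$ differ by a section of $\cT_X\otimes J$~\cite[3.9]{Kat89}. By surjectivity the lifts can be corrected so that they agree. The lifts that agree form a torsor under the kernel tensored with $J$.
\end{proof}

\begin{lemma}\label{lem:frobenius}
Let $k=\Fq$. Let $(\pi,s):H\to B\times X$ be a logarithmically smooth morphism of logarithmic stacks, and let $s':H\to X$ be any morphism. The stack of points $h$ of $H$ with an isomorphism $s(h)\simeq F(s'(h))$ is logarithmically smooth over $B$.
\end{lemma}
\begin{proof}
Let $i:R_0\to R$ be a strict square-zero extension with ideal $J$. We have $J^q=0$ and $(1+J)^q=1$. Hence the logarithmic Frobenius of $R$ factors as $i\circ\phi$, and that of $R_0$ is $\phi\circ i$.

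Suppose we are given an $R_0$-point $h_0$ of the stack and a lift of $\pi(h_0)$. Since $(\pi,s)$ is logarithmically smooth, locally there is a lift $h$ of $h_0$ over the given point of $B$, with $s(h)\simeq s'(h_0)\circ\phi$ extending the given isomorphism. But $s'(h_0)\circ\phi=s'(h)\circ i\circ\phi=F(s'(h))$.
\end{proof}

\subsection{Removing toric singularities and stabilizers}

\begin{lemma}\label{lem:toric}
Let $Y$ be logarithmically smooth. Suppose that $\alpha_1,\dots,\alpha_l\in\Gamma(Y,\bar M_Y)$ generate $\Mgp_{Y,y}$ at every geometric point $y$, and that only finitely many cones
\[
\sigma_y=\operatorname{Hom}(\bar M_{Y,y},\mathbf R_{\ge0})\subset\mathbf R_{\ge0}^l
\]
occur. Then there is a subdivision $\Sigma$ of $\mathbf R^l_{\ge 0}$, depending only on these cones, such that $Y'=Y\times_{\cA^l}\cA_\Sigma$ is a pair. The morphism $Y'\to Y$ is projective and logarithmically \'etale, and it is an isomorphism over $Y^\circ$.
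\end{lemma}
\begin{proof}
Cut the orthant by hyperplanes so that each $\sigma_y$ is a union of cones, and resolve by star subdivisions. This gives a smooth projective subdivision $\Sigma$, with Artin fan $\cA_\Sigma$.

Because the $\alpha_i$ generate $\Mgp_{Y,y}$, the lattice of $\sigma_y$ is the one induced from $\mathbf Z^l$. Near $y$ there is a strict morphism $Y\to\cA_{\sigma_y}$, and $\cA_{\sigma_y}\times_{\cA^l}\cA_\Sigma$ is open in $\cA_\Sigma$. So $Y'\to\cA_\Sigma$ is strict. It is also logarithmically smooth, because $\cA_\Sigma$ is logarithmically \'etale over $k$. It is therefore smooth, and the rays of $\Sigma$ label the boundary divisors.
\end{proof}

\begin{theorem}[{Bergh~\cite[Theorem 1.2]{Ber}; see also~\cite[Theorem B]{BR}}]\label{thm:bergh}
Let $\mathcal X$ be a pair of finite type, with ordered boundary divisors, finite inertia and diagonalizable stabilizers. There is a sequence of blow-ups in smooth centres and roots of boundary divisors, $\mathcal X'\to\mathcal X$, such that the coarse space of $\mathcal X'$ is a pair. Its boundary consists of the images of the transformed boundary divisors and of the exceptional divisors. The sequence is compatible with smooth stabilizer-preserving morphisms.
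\end{theorem}

The new coarse space is projective over the old one~\cite[Introduction]{BR}. By the compatibility, nothing happens over an open substack of $\mathcal X^\circ$ that is a scheme.

\section{Flows and broken orbits}
\secdesc{introduces transversal flows; proves that their spaces of broken orbits are logarithmically smooth}

\subsection{Flows}
Fix $m\ge0$, and let $T=\Gm^m$ act on $\A^m$ by scaling.

\begin{definition}\label{def:flow}
A \emph{flow} consists of the following data:
\begin{enumerate}
\item a quasiprojective pair $X$, with an action of $T$ that preserves the boundary divisors;
\item a $T$-invariant closed subscheme $P\subset\A^m\times X$, proper over $\A^m$, with a $T$-linearized line bundle $L$ that is very ample over $\A^m$;
\item a projective pair $Q$, with a morphism $\iota$ to the fibre of $P$ over $(1,\dots,1)$ that sends $Q^\circ$ into $X^\circ$.
\end{enumerate}
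A section $\xi$ of $\cT_X|_P$ has \emph{weight} $\chi\in\mathbf Z^m$ if $u_*\xi(y)=u^\chi\xi(uy)$ for $u\in T$. We call $\xi$
\begin{itemize}
\item \emph{positive} if it is the restriction of a section of $\cT_X$ whose weight has all its entries $\ge0$;
\item \emph{negative} if its weight has all its entries $\le0$, and $\iota^*\xi$ is the image of a section of $\cT_Q$.
\end{itemize}
The flow is \emph{transversal} if the positive and negative sections generate $\cT_X|_P$.
\end{definition}

\begin{example}\label{ex:group}
Let $G$ be split reductive and let $\Lambda$ be logarithmically homogeneous under $G\times G'$. Let $T$ act through cocharacters $\lambda_1,\dots,\lambda_m$ of $G$ that lie in one closed Weyl chamber. Take $X=Q=\Lambda$ and $P=\A^m\times\Lambda$, with $L$ induced by a linearized very ample bundle on $\Lambda$. Each root has the same sign on all the $\lambda_i$, so each root vector is positive or negative. The Cartan subalgebra and $\operatorname{Lie}G'$ have weight zero. The flow is therefore transversal.
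\end{example}

\subsection{Hyperbolas}\label{sec:hyperbolas}

\begin{lemma}\label{lem:hyperbola}
Let $U$ be an affine pair with an action of $\Gm$ that preserves the boundary divisors. There is a closed subscheme $\tilde U\subset\A^1\times U\times U$, with projections $\tau,p_0,p_1$, such that the following hold.
\begin{enumerate}
\item Over $\tau\ne0$, it is the graph $p_1=\tau\cdot p_0$.
\item It is smooth, and the complement of $\Gm\times U^\circ$ has normal crossings. It is logarithmically smooth over $(\A^1,0)$. The stalks of $\Mgp_{\tilde U}$ are generated by $\tau$ and the pullbacks under $p_0$ of the boundary divisors.
\item The map $\cT_{\tilde U/\A^1}\to p_0^*\cT_U\oplus p_1^*\cT_U$ is the inclusion of a subbundle.
\end{enumerate}
\end{lemma}
\begin{proof}
Define a $B$-point of $\tilde U$ to be an element $\tau\in B$ together with a graded homomorphism
\[
\cO(U)\to B[x,y]/(xy-\tau),\qquad \deg x=1,\quad\deg y=-1 .
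\]
Each graded piece of the target is free of rank one, on a power of $x$ or of $y$. So $\tilde U$ is an affine scheme, whose ring is generated by $\tau$ and the coefficients $\tilde f$ of the images of homogeneous functions $f$. Evaluation at $(1,\tau)$ and at $(\tau,1)$ defines $p_0$ and $p_1$. If $f$ has degree $e$, then
\begin{equation}\label{eq:ends}
p_0^*f=\tau^{\max(0,-e)}\tilde f,\qquad p_1^*f=\tau^{\max(0,e)}\tilde f .
\end{equation}
This gives the closed immersion and (i). The other assertions are clear where $\tau\ne0$.

Consider a point with $\tau=0$. The image of $x=y=0$ is a fixed point $o$ of $U$. Choose homogeneous functions $z_1,\dots,z_l$ whose differentials form a basis at $o$, and which include local equations of the boundary divisors through $o$. This is possible because the ideals of those divisors are graded. Now invert a suitable invariant function that does not vanish at $o$; this replaces $\tilde U$ by a neighbourhood of our point. We may then assume that $z:U\to\A^l$ is \'etale and that the boundary is the preimage of some coordinate hyperplanes.

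The map $(\tau,\tilde z):\tilde U\to\A^{1+l}$ is \'etale. Indeed, a homomorphism from $\cO(U)$ lifts uniquely across a square-zero extension once its values on the $z_i$ are prescribed, and the lift is graded by uniqueness. Now (ii) follows from \eqref{eq:ends}.

For (iii), let $e_i$ be the degree of $z_i$. If $z_i$ is a boundary coordinate, then $\tilde z_i\,\partial/\partial\tilde z_i$ maps to $z_i\,\partial/\partial z_i$ in both summands. Otherwise $\partial/\partial\tilde z_i$ maps to $\partial/\partial z_i$ multiplied by $\tau^{\max(0,-e_i)}$ and by $\tau^{\max(0,e_i)}$ respectively. One of these two factors is $1$.
\end{proof}

\subsection{Chains of hyperbolas}
Fix a flow and a sequence $\nu_1,\dots,\nu_r$ of coordinate cocharacters of $T$. For $(\tau,v)\in\Gm^r\times Q$, define points of $P$ by
\begin{equation}\label{eq:chain}
y_0=\iota(v),\qquad y_p=\nu_p(\tau_p)\,y_{p-1}.
\end{equation}
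Let $Z$ be the normalization of the closure of $\Gm^r\times Q$ in $\A^r\times Q\times P^r$. The $\A^m$-coordinates of the $y_p$ are monomials in $\tau$, and $P$ is closed in $\A^m\times X$. So we may equally well take the closure in $\A^r\times Q\times X^r$.

\begin{proposition}\label{prop:chain}
Suppose that the flow is transversal. Let $U_1,\dots,U_r$ be $T$-invariant affine open subsets of $X$. The open subset of $Z$ on which $y_{p-1}$ and $y_p$ map into $U_p$ for every $p$ is logarithmically smooth, with boundary the complement of $\Gm^r\times Q^\circ$. The stalks of its sheaf $\Mgp$ are generated by the $\tau_p$ and the boundary divisors of $Q$.
\end{proposition}
\begin{proof}
Form $\tilde U_p$ using the action of $\nu_p$. Put $Z_0=Q$ and $Z_p=Z_{p-1}\times_X\tilde U_p$. Here $\tilde U_p$ maps to $X$ by $p_0$, and the new fibre product maps to $X$ by $p_1$. We prove the following by induction on $p$.
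\begin{enumerate}[label=(\alph*)]
\item The scheme $Z_p$ is logarithmically smooth, and its map to $X$ lifts to a map $y_p:Z_p\to P$ that agrees with \eqref{eq:chain} on $Z_p^\circ$.
\item For every negative $\xi$, the section $y_p^*\xi$ is the image of a section of $\cT_{Z_p}$.
\end{enumerate}
For $p=0$ these are part of Definition~\ref{def:flow}. Assume them for $p-1$.

Let $\xi$ be positive, of weight $e\ge0$ for $\nu_p$. Where $\tau\ne0$, the section $(p_0^*\xi,\tau^ep_1^*\xi)$ lies in $\cT_{\tilde U_p/\A^1}$. It therefore does so everywhere, by Lemma~\ref{lem:hyperbola}(iii). Thus the image of $\cT_{\tilde U_p}$ under $p_0$ contains the positive sections. By (b), the image of $\cT_{Z_{p-1}}$ contains the negative ones. Together these generate $\cT_X$ along $y_{p-1}$, so $Z_p$ is logarithmically smooth by Lemma~\ref{lem:transverse}.

In particular $Z_p$ is normal and $Z_p^\circ$ is dense. The latter is an open subset of $\Gm^p\times Q^\circ$, on which \eqref{eq:chain} defines $y_p$. As $P$ is closed in $\A^m\times X$, the map $y_p$ extends to $Z_p$. This proves (a).

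Now let $\xi$ be negative, of weight $-e\le0$ for $\nu_p$, and let $\eta\in\cT_{Z_{p-1}}$ map to $y_{p-1}^*\xi$. Over $Z_p$, consider the section
\[
\tilde\xi=(\tau_p^e\,y_{p-1}^*\xi,\;y_p^*\xi)
\]
of $p_0^*\cT_X\oplus p_1^*\cT_X$. It lies in the subbundle $\cT_{\tilde U_p/\A^1}$ over $Z_p^\circ$, hence everywhere. The sections $\tau_p^e\eta$ and $\tilde\xi$ have the same image in $\cT_X$ at the junction, so together they define a section of $\cT_{Z_p}$. Its image at the far end is $y_p^*\xi$. This proves (b).

Finally, $Z_r$ is finite over the ordinary fibre product $Q\times_X\tilde U_1\times_X\dots\times_X\tilde U_r$. That fibre product is closed in the open subset of $\A^r\times Q\times X^r$ defined by the $U_p$. Since $Z_r$ is normal with $Z_r^\circ$ dense, it is the open subset of $Z$ in the statement. The stalks of $\Mgp$ on a fibre product are generated by those of the factors. So the last assertion follows by induction from Lemma~\ref{lem:hyperbola}(ii).
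\end{proof}

\section{Families over Olsson cubes}
\secdesc{resolves the transport between opposite vertices of a cube, by variation of quotients along a path of edges}

\subsection{Admissible families}
Let $S$ be a pair with boundary divisors $D_1,\dots,D_m$. They define a smooth morphism $S\to\cA^m$. The \emph{Olsson cube} of $S$ is
\[
\square_S=S\times_{\cA^m}(\cA^m\times\cA^m),
\]
where the second factor maps to $\cA^m$ by multiplication $(a,b)\mapsto ab$. It is an Olsson cone in the sense of~\cite{BCW}, and it is smooth over $k$. If $t_i$ is an equation of $D_i$, then $\square_S$ is the quotient of $\{a_ib_i=t_i \text{ for all } i\}$ by the action $u(a,b)=(ua,u^{-1}b)$ of $T$. Write $A_i$ and $B_i$ for the divisors $a_i=0$ and $b_i=0$.

The \emph{initial vertex} $S_0$ is the open substack where all the $a_i$ are invertible. The \emph{final vertex} $S_1$ is the one where all the $b_i$ are invertible. Both are isomorphic to $S$, and they meet in $S^\circ$. The \emph{edge} $E_i$ is the open substack where $b_j$ is invertible for $j<i$ and $a_j$ is invertible for $j>i$. The edges $E_1,\dots,E_m$ form a path from $S_0$ to $S_1$.

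\begin{definition}
A \emph{family} over $S$ consists of
\begin{enumerate}
\item a representable proper morphism $\cP\to\square_S$, with a line bundle $\cL$ on $\cP$;
\item a representable smooth proper morphism $\cQ\to S$, with a labelled relative normal crossings divisor;
\item an $S$-morphism $\cQ\to\cP|_{S_0}$.
\end{enumerate}
A flow defines a family: pull back $[P/T]\to\cA^m$ and $L$ along $a$, and take $\cQ=Q\times S$. A family is \emph{admissible} if, locally in the smooth topology of $S$, it is isomorphic to the family of a flow taken from a finite list of transversal flows. These flows may be defined over finite extensions of $k$.
\end{definition}

We make $\cQ$ into a pair by adding the $D_i$ to its boundary. As the two vertices agree over $S^\circ$, we get a morphism $\cQ^\circ\to\cP|_{S_1}$, which we call \emph{transport}.

\begin{theorem}\label{thm:transport}
For every admissible family there is a pair $W$, with a representable proper morphism $W\to\cQ$ that restricts to an isomorphism $W^\circ\to\cQ^\circ$, such that the following hold.
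\begin{enumerate}
\item Transport extends to a morphism $W\to\cP|_{S_1}$.
\item The morphism $W\to S$ is logarithmically smooth.
\item For a fixed list of flows, the formation of $W$ and of its labelled boundary commutes with smooth base change in $S$.
\item If $S$ is a quasiprojective scheme and $\cQ$ is projective over $S$, then $W$ is projective over $S$.
\end{enumerate}
\end{theorem}

The theorem includes equivariance. If a smooth group $H$ acts on $S$ and on the family, preserving the labelled divisors, we may apply the theorem over $[S/H]$ and pull back. Then $H$ acts on $W$.

\subsection{Stable loci}
For each flow in the list, use $L$ to embed $P$ equivariantly in $\A^m\times\PP(V)$, where $\PP(V)$ is the space of lines in a representation $V$ of $T$. Choose an integer $M$ such that all the entries of all the weights of these representations lie in $[-M,M]$.

Let $1\le i\le m$ and $c\in\frac12+\mathbf Z$. Define $\cP_{i,c}\subset\cP|_{E_i}$ to be the open locus where some section of $\cL^{2e}(2ecA_i)$ does not vanish. Here $e>0$, and the section need only be defined over a smooth chart of $S$. This definition commutes with smooth base change.

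We compute it for the family of a flow over $S=\A^m$. The stack $\cP|_{E_i}$ is the quotient, by the $i$th factor of $T$, of the scheme of triples $(t,b_i,y)$. Here $y\in P$ lies over $(t_1,\dots,t_{i-1},a_i,1,\dots,1)$, and $a_ib_i=t_i$. Let $y_{<c}$ and $y_{>c}$ be the parts of a homogeneous coordinate vector of $y$ whose weights, for the $i$th factor, are less and greater than $c$.

\begin{lemma}\label{lem:stable}
The locus $\cP_{i,c}$ is defined by the condition
\begin{equation}\label{eq:stable}
(y_{<c}\ne0\ \text{ or }\ b_i\ne0)\quad\text{and}\quad(y_{>c}\ne0\ \text{ or }\ a_i\ne0).
\end{equation}
Over any scheme smooth over $S$, it is proper, with finite inertia and diagonalizable stabilizers, and its coarse space is projective. It agrees with $\cP$ over $S^\circ$, and $\cP_{m,-M-1/2}=\cP|_{S_1}$.
\end{lemma}
\begin{proof}
Choose a basis of $V$ consisting of eigenvectors for $T$. After taking a power, a section of $\cL^{2e}(2ecA_i)$ is a combination, with coefficients from the base, of monomials in $a_i$, $b_i$ and the coordinates on $V$. These monomials have degree $2e$ in the coordinates and total weight $2ec$.

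No coordinate has weight $c$. So such a monomial must contain two coordinates with weights on opposite sides of $c$, or $a_i$ and a coordinate of weight less than $c$, or $b_i$ and a coordinate of weight greater than $c$. Conversely, each such couple supports a monomial of the required kind. This gives \eqref{eq:stable}.

Where one of these monomials is invertible, we have an affine scheme with a homogeneous unit of nonzero weight. Its quotient stack is therefore the quotient of an affine scheme by a finite diagonalizable group. The coarse spaces of these quotients glue to the relative $\operatorname{Proj}$ of the algebra of sections. That algebra is of finite type, and its degree zero part is finite over the base. The remaining assertions are read off from \eqref{eq:stable}.
\end{proof}

\subsection{The common refinement}
Let $\cW$ be the normalization of the closure of $\cQ|_{S^\circ}$ in the fibre product over $S$
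\[
\cQ\times\prod_{i=1}^m\ \prod_{|c|\le M+1/2}\cP_{i,c}.
\]
It is proper over $S$, and it equals $\cQ$ over $S^\circ$. Its formation commutes with smooth base change.

\begin{proposition}\label{prop:W}
The stack $\cW$ is logarithmically smooth, with boundary the complement of $\cQ^\circ$. The stalks of $\Mgp_\cW$ are generated by the boundary divisors of $\cQ$ and the pullbacks of the $A_i$ from the factors $\cP_{i,c}$.
\end{proposition}
\begin{proof}
We may assume that the family is that of a flow, over $S=\A^m$. On the factor with $c=M+\frac12$ the function $a_i$ is invertible, and we use the action to set $a_i=1$. On the factor with $c=-M-\frac12$ we set $b_i=1$ in the same way. On the remaining factors we pass to the $\Gm$-torsors described above. This gives a scheme $\tilde W$, which is a torsor over $\cW$ under a torus.

Write $a_{i,c}$ for the function $a_i$ on the factor $(i,c)$. List the couples $(i,j)$ with $j\in\mathbf Z$ and $|j|\le M$, first by increasing $i$ and then by decreasing $j$. Number them $p=1,\dots,r$. For $p=(i,j)$, let $\nu_p$ be the $i$th coordinate cocharacter and put
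\[
\tau_p=a_{i,j-1/2}/a_{i,j+1/2}.
\]
Let $y_{p-1}$ and $y_p$ be the points of $P$ given by the factors $(i,j+\frac12)$ and $(i,j-\frac12)$. Over $S^\circ$ these coordinates identify $\tilde W$ with $\Gm^r\times Q$, and the points $y_p$ satisfy \eqref{eq:chain}.

We make the following claim. Let $R$ be a discrete valuation ring, and consider a map $\operatorname{Spec}R\to\tilde W$ whose generic point lies over $S^\circ$. Then, for every $p$, we have $\tau_p\in R$, and some $T$-invariant affine open subset $U_p\subset X$ contains the reductions of both $y_{p-1}$ and $y_p$.

Fix $i$. Let $\sum_je_j$ be a coordinate vector of the point on the factor $(i,M+\frac12)$, decomposed by weight for the $i$th factor of $T$. Write $\operatorname{val}$ for the valuation; on vectors, it is the least valuation of a coordinate. Consider the concave function
\[
\phi(\theta)=\min_j\bigl(\operatorname{val}(e_j)+j\theta\bigr),\qquad 0\le\theta\le\operatorname{val}(t_i).
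\]
Put $\theta_c=\operatorname{val}(a_{i,c})$. The point on the factor $(i,c)$ has coordinate vector $\sum_ja_{i,c}^je_j$. Its reduction has a nonzero component of weight $j$ exactly when $j$ attains the minimum at $\theta_c$. The right and left derivatives of $\phi$ are the least and the greatest such $j$. So \eqref{eq:stable} says that
\[
\phi'_+(\theta_c)<c\ \text{ if }\ \theta_c<\operatorname{val}(t_i),\qquad
\phi'_-(\theta_c)>c\ \text{ if }\ \theta_c>0 .
\]
Take $c=j+\frac12$ and $c'=j-\frac12$. If $\theta_{c'}<\theta_c$, then $\phi'_+(\theta_{c'})<c'<c<\phi'_-(\theta_c)$, which contradicts concavity. Hence $\theta_c\le\theta_{c'}$, and $\tau_p\in R$.

If $\theta_c=\theta_{c'}$, then $\tau_p$ is a unit, and any invariant affine neighbourhood of the reduction of $y_{p-1}$ will serve as $U_p$. Otherwise
\[
c>\phi'_+(\theta_c)\ge\phi'_-(\theta_{c'})>c',
\]
so both derivatives equal $j$. A coordinate of $e_j$ of least valuation is then nonzero at both reductions. Thus $y_{p-1}$ and $y_p$ are $R$-points of a single invariant affine open subset of $P$.

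Let $f$ be a function on that open set, homogeneous of degree $e$ for $\nu_p$. Send it to $x^ef(y_{p-1})$ if $e\ge0$, and to $y^{-e}f(y_p)$ if $e\le0$. This defines an equivariant map
\[
\operatorname{Spec}R[x,y]/(xy-\tau_p)\longrightarrow P
\]
through $y_{p-1}$ and $y_p$. Choose $U_p$ to contain the image in $X$ of the node of the special fibre. Being open and invariant, it contains the images of both branches, and hence both reductions. The claim is proved.

Every point of $\tilde W$ not lying over $S^\circ$ is the centre of such a valuation. Since $\tilde W$ is normal, the $\tau_p$ are regular on it. Conversely, all the coordinates $t_i$, $a_{i,c}$ and $b_{i,c}$ are monomials in the $\tau_p$ with nonnegative exponents. So $\tilde W$ is the open subset defined by the conditions \eqref{eq:stable} in the scheme $Z$ of Proposition~\ref{prop:chain}. By the claim, it is contained in the union of the open sets treated there. That proposition now gives both assertions, since each $\tau_p$ is a ratio of equations of pullbacks of $A_i$.
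\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Apply Lemma~\ref{lem:toric} to $\cW$ and the divisors of Proposition~\ref{prop:W}. Only finitely many cones occur, because the list of flows is finite. Fix the subdivision, and an ordering of its rays, in terms of that list. We obtain a pair $\cW'$.

Let $R$ be an affine scheme smooth over $S$. The stack $\cW'_R$ is representable and proper over the product of $\cQ_R$ and the stable loci. By Lemma~\ref{lem:stable}, it has finite inertia and diagonalizable stabilizers. Apply Theorem~\ref{thm:bergh}, and let $W_R$ be the resulting coarse space. It contains $\cQ_R^\circ$ as the complement of its boundary. It maps to $\cQ_R$ and to $\cP_R|_{S_1}$, since these are algebraic spaces.

A smooth morphism $R'\to R$ induces a smooth stabilizer-preserving morphism $\cW'_{R'}\to\cW'_R$. Hence $W_{R'}=W_R\times_RR'$. These identifications are determined on dense open subsets, so they satisfy the cocycle condition. The $W_R$ therefore descend to a smooth stack, representable and proper over $S$, with normal crossings boundary.

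To label the boundary canonically, blow up its strata in order of decreasing codimension, and label each resulting divisor by the codimension of the stratum it comes from. The result is $W$. It satisfies (i) and (iii).

By (iii), $W$ is locally the base change of the stack attached to a flow over $\cA^m$. That stack is a pair, and $\cA^m$ is logarithmically \'etale over $k$. So it is logarithmically smooth over $\cA^m$, which gives (ii).

In the situation of (iv), the construction applies with $R=S$. The coarse space of $\cW$ is finite over the product of $\cQ$ and the coarse spaces of the $\cP_{i,c}$, which is projective over $S$. Each later step is projective on coarse spaces.
\end{proof}

\section{The Lang isogeny}\label{sec:lang}
\secdesc{applies the construction to a principal bundle on the cube of a toroidal compactification}

Let $k=\Fq$, and let $\bar G$ be as in Theorem~\ref{thm:lang}. We regard it as a pair, with boundary divisors $D_1,\dots,D_m$ defined over $\Fq$. The wonderful compactification of a split adjoint group is an example. For any $G$, one is obtained from a smooth projective Galois-invariant subdivision of a Weyl chamber, after barycentric subdivision; see~\cite[\S6.2]{BK} and~\cite{Nat}.

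We use the local structure theorem~\cite[\S6.2]{BK}. Over an extension of $\Fq$, the variety $\bar G$ is covered by the $G\times G$-translates of finitely many cells $U^-\times T_\sigma\times U$. Here $U^-$ and $U$ are opposite maximal unipotent subgroups, and $T_\sigma$ is the toric variety of a smooth cone $\sigma$ contained in a Weyl chamber. This has two consequences. First, $\bar G$ is logarithmically homogeneous under $G\times G$. Second, locally in the smooth topology of $\bar G$, the tautological point $g$ of $G$ has the form
\begin{equation}\label{eq:cartan}
g=h\,\lambda_1(t_1)\cdots\lambda_m(t_m)\,h'.
\end{equation}
In this formula $h$ and $h'$ are regular maps to $G$, and $t_i$ is an equation of $D_i$. Each $\lambda_i$ is zero or the generator of a ray of $\sigma$.

\begin{proof}[Proof of Theorem~\ref{thm:lang}]
Take $S=\bar G$. Glue the trivial $G$-bundles on $S_0$ and $S_1$ along $S^\circ=G$ by means of $g$. By \eqref{eq:cartan}, this bundle extends to $\square_S$ locally on $S$: the extension is induced by $(\lambda_1,\dots,\lambda_m)$ from the $T$-torsor attached to $a$. The complement of $S_0\cup S_1$ has codimension at least two in the smooth stack $\square_S$, and $G$ is affine. So isomorphisms of $G$-bundles extend uniquely across it. The local extensions therefore glue to a bundle $\cE$ on $\square_S$, which is equivariant for $G\times G$.

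Let $\cP=\cE\times^G\bar G$, formed using left translation. Let $\cL$ be induced by a linearized very ample bundle, and let $\cQ=\cP|_{S_0}=\bar G\times\bar G$. This family is admissible, by Example~\ref{ex:group}. It is equivariant for the action of $G^3$ given by
\[
(h_1,h_0,h')\cdot(g,x)=(h_1gh_0^{-1},\,h_0xh'^{-1}).
\]
Theorem~\ref{thm:transport} gives a $G^3$-equivariant projective pair $W$ with $W^\circ=G\times G$, on which $g$, $x$ and $gx$ extend to morphisms to $\bar G$. The third morphism is equivariant for the projection $G^3\to G\times G$ to $(h_1,h')$. It is therefore surjective on logarithmic tangent bundles, and so logarithmically smooth.

By Lemma~\ref{lem:frobenius}, the logarithmic scheme $Y_0$ defined over $W$ by the equation $gx=F(x)$ is logarithmically smooth. It is finite over $W$. Its open subset $Y_0^\circ$ consists of the points $(F(x)x^{-1},x)$ with $x\in G$. The group $G\times G(\Fq)$ acts on $Y_0$ through $(h,h')\mapsto(F(h),h,h')$. The boundary divisors of $W$ are invariant, and they generate the stalks of $\Mgp_{Y_0}$. So Lemma~\ref{lem:toric} gives an equivariant modification $Y$ of $Y_0$ that is a projective pair.
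\end{proof}

Let $G$ act on $\bar G$ by $g\mapsto F(h)gh^{-1}$. By Lang's theorem, the open substack $[G/G]$ of $[\bar G/G]$ is the classifying stack of $G(\Fq)$.

\begin{corollary}\label{cor:level}
Let $\mathcal S\to[\bar G/G]$ be a smooth morphism. The induced $G(\Fq)$-cover of $\mathcal S^\circ$ is the complement of the boundary in a pair that is representable and proper over $\mathcal S$. The action of $G(\Fq)$ extends to this pair.
\end{corollary}
\begin{proof}
Pull back the morphism $[Y/G]\to[\bar G/G]$ that extends the Lang isogeny.
\end{proof}

For the Weil restriction of a reductive group from a reduced divisor, this is the form in which the Lang isogeny is used to add level structure to degenerate shtukas in~\cite{Laf02}.

\section{Shtukas}
\secdesc{constructs logarithmic Hecke correspondences from loop rotation; intersects them with Frobenius; indicates where the method stops}

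\subsection{Levels and modifications}\label{sec:levels}
We return to the notation $C$, $N$ and $G$ of the introduction. Let $K$ be the Weil restriction of $G$ from $N$ to $\Fq$. Since $N$ is reduced, $K$ is reductive, and it becomes a product of copies of $G$ over a finite extension.

A \emph{level} is a pair $\Lambda$ that is logarithmically homogeneous under $K\times K'$, for some connected linear group $K'$. A $G$-bundle $\cE$ on $C$ determines a twist $\Lambda_\cE=\cE|_N\times^K\Lambda$. Let $\Bun_\Lambda$ be the stack of $G$-bundles $\cE$ with a section of $\Lambda_\cE$. It is a pair.

Suppose that the legs of a shtuka avoid $N$. A \emph{$\Lambda$-structure} on it is a section $\ell$ of $\Lambda^\circ_{\cE_0}$ whose transport $\ell'$ to $\cE_n$ satisfies $F^*\ell'=\ell$.

\begin{example}\label{ex:levels}
A toroidal compactification of $K$, with $K'=K$, gives the full level structures of Theorem~\ref{thm:main}. A flag variety of $K$, with $K'=1$, gives a parahoric level. For the pro-$p$ Iwahori level, let $K'$ be a maximal torus of a Borel subgroup $B\subset K$, and take $\Lambda=K\times^B\bar K'$ for a toroidal compactification $\bar K'$ of that torus.
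\end{example}

Let $\Gr$ be the affine Grassmannian of $G$. It is acted on by the positive loop group $L^+G$, and by the group $\operatorname{Aut}$ of changes of formal coordinate. By an \emph{equivariant resolution} of $\Gr^{\le\mu}$ we mean a smooth projective variety $\tGr$, acted on by a finite type quotient of $L^+G\rtimes\operatorname{Aut}$, with an equivariant birational morphism to $\Gr^{\le\mu}$.

Such resolutions exist for every $\mu$. One may take the generalized Demazure resolutions~\cite{GL,Ric}, which are twisted products of quotients of standard parahoric groups; the group $\operatorname{Aut}$ acts because it preserves these parahoric groups. Given a family of curves, a $G$-bundle and a section in the smooth locus, we may twist $\tGr$ by the torsor of formal coordinates and trivializations along that section.

Fix such resolutions for $\mu_1,\dots,\mu_n$. Let $\Sht^\circ_\Lambda$ be the stack of shtukas with legs outside $N$, with modifications lifted to the twisted resolutions, and with a $\Lambda$-structure.

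\begin{theorem}\label{thm:shtukas}
There is a pair $\Sht_\Lambda$, representable and proper over $\Sht$ and logarithmically smooth over $(C,N)^n$, with the following property. Its restriction to $(C\smallsetminus N)^n$ is the complement of its boundary, and is equal to $\Sht^\circ_\Lambda$. The action of $K'(\Fq)$ extends to $\Sht_\Lambda$.
\end{theorem}

By Example~\ref{ex:levels}, this contains Theorem~\ref{thm:main}.

\subsection{The flow of loop rotation}
Fix one coweight $\mu$, with resolution $\tGr$, and fix a faithful representation of $G$. A modification at $x$ is \emph{bounded by $d$} if the associated vector bundles satisfy
\[
\cV(-dx)\subset\cV'\subset\cV(dx).
\]
These modifications form a projective scheme, embedded in the Grassmannians of $\cV(dx)/\cV(-dx)$. It depends only on the formal neighbourhood of $x$~\cite[\S3.1]{Zhu}. Choose $d$ so that it contains $\Gr^{\le\mu}$.

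Let $k$ be a finite extension of $\Fq$ that splits $N$, and let $c\in N(k)$. Write $K\times K'=G\times H$, where $G$ is the factor at $c$. We construct a flow with $m=1$. Let $w$ be the coordinate on $\PP^1$, and let $T=\Gm$ act by $w\mapsto uw$.

\begin{itemize}
\item Let $P$ parameterize tuples $(a,\cF,\varphi,\ell)$. Here $a\in\A^1$, and $\cF$ is a $G$-bundle on $\PP^1$. The trivialization $\varphi$ of $\cF$ away from $a$ is bounded by $d$, and $\ell$ is a point of $\cF|_0\times^G\Lambda$. Let $L$ be a very ample product of powers of the Pl\"ucker bundle and of the bundle induced by a linearized ample bundle on $\Lambda$.

\item Choose a quasicompact open substack of $\Bun_G(\PP^1)$, given by a Harder--Narasimhan truncation, that contains all these $\cF$. Let $\cU$ parameterize its bundles together with a trivialization along $e\cdot\infty$. For large $e$, this is a smooth quasiprojective scheme~\cite[\S3]{Var}. We also take $e>2d$. Let $X$ be the bundle over $\cU$ with fibres $\cF|_0\times^G\Lambda$, with its boundary induced from that of $\Lambda$.

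\item When $a=1$, the bundle $\cF$ is trivialized at $0$. The coordinate $w-1$ then gives a map $\iota$ from $Q=\tGr\times\Lambda$ to the fibre of $P$ over $a=1$.
\end{itemize}

\begin{proposition}\label{prop:loop}
These data form a transversal flow.
\end{proposition}
\begin{proof}
Restricting $\varphi$ to $e\cdot\infty$ gives a proper equivariant morphism $P\to\A^1\times X$. Two points with the same image, over any ring, differ by a map $\gamma:\PP^1\smallsetminus a\to G$. The matrix entries of $\gamma-1$ are sections of $\cO(2d\cdot a-e\cdot\infty)$, so they vanish. The morphism is thus a proper monomorphism, that is, a closed immersion. We therefore have a flow.

Let $\cU'\to\cU$ be the $G$-torsor of trivializations of $\cF|_0$, so that $X=(\cU'\times\Lambda)/G$. At a point of $P$, the trivialization $\varphi$ is defined on the whole formal disc at $\infty$. Regluing $\cF$ along the punctured disc gives the \v Cech map
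\[
\fg((w^{-1}))\longrightarrow H^1\bigl(\PP^1,\operatorname{ad}\cF(-0-e\cdot\infty)\bigr)=\cT_{\cU'} .
\]
It is surjective because $\A^1$ is affine, and it kills $w^{-e}\fg[[w^{-1}]]$. Each $\xi w^j$, for $\xi\in\fg$ and $j\in\mathbf Z$, therefore defines a section of $\cT_X|_P$. This section has weight $-j$.

The pullback of $\cT_X$ to $\cU'\times\Lambda$ is the quotient of $\cT_{\cU'}\oplus\cT_\Lambda$ by the diagonal copy of $\fg$. So the image of $\cT_{\cU'}$ contains the directions along $\Lambda$ generated by $\fg$. Since $\fg\oplus\operatorname{Lie}H$ generates $\cT_\Lambda$, the sections $\xi w^j$ and $\operatorname{Lie}H$ generate $\cT_X|_P$.

The group $H$ acts on $X$ and commutes with $T$, so its Lie algebra gives positive sections. For $j\le0$, the section $\xi w^j$ comes from the action on $X$ that changes the trivialization along $e\cdot\infty$. So it is positive too.

For $j>0$, consider the infinitesimal automorphism $\gamma=1+\epsilon\,\xi w^j$ of the trivial bundle on $\A^1$. Replacing $\varphi$ by $\gamma\varphi$ leaves $\cF|_{\A^1}$ unchanged, and reglues $\cF$ at $\infty$ by $\gamma$. On $Q$, the element $\gamma$ acts through its expansion at $w=1$ on $\tGr$, and through its value at $w=0$ on $\Lambda$. The map $\iota$ is equivariant for these actions. This gives a section of $\cT_Q$ whose image agrees with $\iota^*(\xi w^j)$ on $Q^\circ$, and hence everywhere. So $\xi w^j$ is negative.
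\end{proof}

\subsection{Logarithmic Hecke correspondences}

\begin{proposition}\label{prop:hecke}
There is a pair $\cH$ with an action of $K'$, an invariant morphism $\pi:\cH\to(C,N)$, and equivariant morphisms $s,s':\cH\to\Bun_\Lambda$, with the following properties.
\begin{enumerate}
\item The morphism $(\pi,s)$ is representable, proper and logarithmically smooth.
\item The stack $\cH^\circ$ parameterizes a point $x\notin N$, an object $(\cE,\ell)$ of $\Bun_\Lambda^\circ$, and a point of the twist of $\tGr$ at $x$. The map $s$ gives $(\cE,\ell)$, and $s'$ gives the modified bundle with the transported section. The modification extends over $\cH$ and is bounded by $\mu$.
\item Over $C\smallsetminus N$, the pullbacks under $s$ and $s'$ of each boundary divisor of $\Bun_\Lambda$ agree. On all of $\cH$, the multiplicities of these pullbacks along the boundary are bounded.
\end{enumerate}
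\end{proposition}
\begin{proof}
Let $S=C\times\Bun_G(C)$, with universal point $x$, universal bundle $\cE$, and the single boundary divisor $\{x\in N\}$. Its cube $\square_S$ is an Olsson edge, with divisors $A$ and $B$.

Let $\mathcal C$ be the blow-up of $C\times\square_S$ along the part of the graph of $x$ that lies over $B$. The strict transforms of $N$ and of $x$ lie in the smooth locus of $\mathcal C\to\square_S$. Over $S_0$ they are disjoint, while over $S_1$ the curve is unchanged.

Let $\cP$ parameterize modifications $\cE'$ of the pullback of $\cE$ to $\mathcal C$, along $x$ and bounded by $d$, together with a section of $\Lambda_{\cE'}$. Define $\cL$ by the same formula as $L$. Let $\cQ$ be the product over $S$ of $\Lambda_\cE$ and the twist of $\tGr$ along $x$ in $\mathcal C|_{S_0}$. Since $x$ and $N$ are disjoint there, $\cQ$ maps to $\cP|_{S_0}$.

We check that this family is admissible. Near $c\in N(k)$, choose an \'etale coordinate $z$ that vanishes at $c$, and put $t=z(x)$. Pass to a smooth chart of $S$ over which $\cE$ is trivialized on the formal neighbourhood of the divisor $N+x$. Over $\{ab=t\}$, the blow-up has a chart with coordinate $w=z/b$, of weight one. In that chart, $c$ is the section $w=0$ and $x$ is the section $w=a$. The formal neighbourhood of these sections is identified with the corresponding one in $\PP^1$. So the family is that of the flow in Proposition~\ref{prop:loop}.

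Where $x\notin N$, a coordinate at $x$ and trivializations at $x$ and along $N$ identify the family with the fibre of any of these flows over $a=1$. There is one flow for each geometric point of $N$, so the list is finite.

Let $\cH$ be the pair given by Theorem~\ref{thm:transport}. It is $K'$-equivariant. Define $s$ by the map to $\cQ$, and $s'$ by the map to $\cP|_{S_1}$. The bound $\mu$ holds on the dense open substack $\cH^\circ$, and hence everywhere. This gives (ii).

The first part of (iii) holds because, over $C\smallsetminus N$, the modification identifies $\Lambda_\cE$ with $\Lambda_{\cE'}$. The second part holds because $\cH$ and these divisors are locally pulled back from finitely many models of finite type.

It remains to see that $(\pi,s)$ is logarithmically smooth. Let $W$ be the model attached to one of the flows over $\A^1$. Locally, $(\pi,s)$ is a base change of $W\to\A^1\times\Lambda$. The group $G\times H$ acts on the flow, with $G$ acting by constant automorphisms of the trivial bundle, and this action commutes with $T$. So it acts on $W$ over $\A^1$, and $W\to\Lambda$ is equivariant. Hence $\cT_{W/\A^1}\to\cT_\Lambda$ is surjective. Since $W$ is logarithmically smooth over $\A^1$, it is logarithmically smooth over $\A^1\times\Lambda$.
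\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shtukas}]
Let $\cH_i$ be the correspondence of Proposition~\ref{prop:hecke} for $\mu_i$, and form the logarithmic fibre product
\[
\cH=\cH_1\times_{\Bun_\Lambda}\dots\times_{\Bun_\Lambda}\cH_n ,
\]
matching the map $s'$ of each factor with the map $s$ of the next. Write $s$ and $s'$ for the two outer maps. By base change and composition, $\cH\to C^n\times\Bun_\Lambda$ is logarithmically smooth, where the second component is $s$.

Let $\cY$ be the logarithmic stack of points $h$ of $\cH$ with an isomorphism $s(h)\simeq F(s'(h))$. By Lemma~\ref{lem:frobenius}, it is logarithmically smooth over $(C,N)^n$. The group $K'(\Fq)$ acts on it.

The stack $\cH$ is representable and proper over the stack of chains of modifications bounded by the $\mu_i$. Likewise $\Bun_\Lambda$ is representable and proper over $\Bun_G(C)$. As $\cY$ is finite over the corresponding ordinary fibre product, it is representable and proper over $\Sht$.

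Consider a geometric point of $\cY$ whose legs avoid $N$, and a boundary divisor of $\Bun_\Lambda$. By Proposition~\ref{prop:hecke}(iii), its pullbacks at all the vertices of the chain give the same element $\delta$ of the stalk of $\bar M_\cY$. The Frobenius condition gives $\delta=q\delta$, so $\delta=0$. The point therefore lies over $\cH_i^\circ$ for each $i$. It follows that the restriction of $\cY$ to $(C\smallsetminus N)^n$ is $\cY^\circ$. By Proposition~\ref{prop:hecke}(ii), this is $\Sht^\circ_\Lambda$.

Finally, the boundary divisors of the $\cH_i$ are invariant under $K'$, and they generate the stalks of $\Mgp_\cY$. Each cone $\sigma_y$ is cut out in a face of the orthant by the linear equations that match the pullbacks of the boundary of $\Bun_\Lambda$. These equations have bounded integer coefficients, by Proposition~\ref{prop:hecke}(iii), so only finitely many cones occur. Lemma~\ref{lem:toric} gives a pair $\Sht_\Lambda$, equivariant, projective and logarithmically \'etale over $\cY$. It has all the stated properties.
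\end{proof}

\subsection{Where the method stops}

\subsubsection{}
We do not treat nonreduced levels. If $N$ has a multiple point, the Weil restriction of $G$ is not reductive, and we have no logarithmically homogeneous compactification of it to use as $\Lambda$. Loop rotation would also act nontrivially on the level itself. In particular, the results here do not resolve Lafforgue's compactifications at nonreduced level.

\subsubsection{}
The stack $\Sht_\Lambda$ is proper over $\Sht$, but usually not over $C^n$: we have not compactified in the Harder--Narasimhan direction. Corollary~\ref{cor:level} adds reduced level structure to a compactification only when the latter maps smoothly to $[\bar K/K]$, and this must be checked separately.

\end{document}
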